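# Motion by curvature for the two-dimensional Allen–Cahn equation with space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalised stochastic Allen–Cahn equation on the two-dimensional torus (the dynamical $\Phi^4_2$ model) converges to curve shortening flow as the interface width $\varepsilon$ tends to zero. The temperature may be any positive power of $\varepsilon$, or as large as $|\log\varepsilon|^{-40}$. The proof regularises the noise at polynomial resolution and then applies a relative energy argument to the free energy of the law of the solution.

## 1. Introduction

### 1.1 The result

On $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ consider
$$\partial_t\Phi=\Delta\Phi+\varepsilon^{-2}\big(\Phi-{:}\Phi^3{:}\big)+\sqrt{2\theta}\,\dot B,\tag{1.1}$$
where $\dot B$ is space-time white noise. Let $\bar Z$ solve
$$\partial_t\bar Z=(\Delta-2\varepsilon^{-2})\bar Z+\sqrt{2\theta}\,\dot B,\qquad \bar Z_0=0.$$
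Wick powers refer to the stationary law of this linear equation. By [DD, MW], (1.1) has a unique global solution, $\Phi-\bar Z$ is function-valued, and $\Phi$ is the limit of the renormalised equations with mollified noise.

In two dimensions the temperature $\theta$ is invariant under diffusive rescaling. Thus the noise is small at the scale of the interface exactly when $\theta\to0$.

Let $\Gamma_t$ be a finite union of disjoint, smooth, embedded closed curves moving by curvature. Assume that $\Gamma_t$ separates two regions, on which $\chi_t=1$ and $\chi_t=-1$.

**Theorem 1.** *Suppose that, for some fixed $n_0$,*
$$\varepsilon^{n_0}\le\theta\le|\log\varepsilon|^{-40}.$$
*Let the initial data be deterministic, with $|\Phi_0|\le1$ and*
$$\sup_{\operatorname{dist}(x,\Gamma_0)\ge a}|\Phi_0-\chi_0|=O(\varepsilon^n)\quad\text{for all }a,n>0.$$

*(i) If the flow is smooth on $[0,T]$, then, as $\varepsilon\to0$,*
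$$\sup_{t\le T}\|\Phi_t-\bar Z_t-\chi_t\|_{L^2(\mathbb T^2)}\to0\quad\text{in probability.}$$

*(ii) If $\Gamma_0$ is a single contractible curve, this holds for every $T$. After extinction, $\chi_t$ is the constant exterior phase.*

A mode-by-mode estimate gives $\bar Z\to0$ in $C([0,T];H^{-s})$ for every $s>0$. Hence $\Phi\to\chi$ in that space, in probability.

### 1.2 Previous results

The problem goes back to the formal work of Kawasaki and Ohta [KO]. The deterministic limit is classical [ESS, dMS].

- **White noise in one dimension.** The interface motion was derived by Funaki [F1] and by Brassesco, De Masi and Presutti [BDP]. See Xu, Zhao and Zhou [XZZ] for the full range of power-law intensities.
- **Regular noise in higher dimensions.** Funaki [F2] and Weber [We] treat noise that is constant in space and smoothed in time. Xu and Zhou [XZ] allow finitely many smooth spatial modes, again smoothed in time. These limits are stochastic curvature flows.
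- **Coloured thermal noise.** The closest result is due to Bertini, Buttà and Pisante [BBP]. In dimensions two and three they prove a large deviation upper bound whose rate function vanishes only on Brakke flows. Their noise is $\sqrt{2\theta}\,j_\varepsilon*\dot B$, subject to
$$\varepsilon\theta\|\nabla j_\varepsilon\|_2^2+\varepsilon^{-1}\theta\|j_\varepsilon\|_2^2\to0.$$
This excludes white noise and forces $\theta=o(\varepsilon)$. In two dimensions with correlation length $\varepsilon$, it forces $\theta=o(\varepsilon^3)$.
- **White noise for Cahn–Hilliard.** Sharp interface limits are known when the intensity is a sufficiently large power of $\varepsilon$ [BYZ, BM].

To my knowledge, Theorem 1 is the first derivation of motion by curvature from (1.1). It also passes the threshold $\theta=o(\varepsilon)$, beyond which the thermal energy of the bulk exceeds the energy of the interface, even after coarse-graining at scale $\varepsilon$.

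The exponent 40 is not optimised. Fixed $\theta>0$, dimension three, and the generation of interfaces from general data are not treated.

### 1.3 Method

The starting point is the idea of Katsoulakis, Kossioris and Lakkis [KKL] for the one-dimensional equation. They project the noise onto a finite-dimensional space and study the regularised equation through a probabilistic maximum principle and linear stability. They compare it with the original equation, with a constant of order $\exp(C\varepsilon^{-4})$.

We use a projection that preserves reversibility and translation invariance. A Girsanov coupling, in the spirit of [KS], shows that polynomial resolution suffices. At that resolution the stochastic convolution is still uniformly small.

Linear stability is needed only in a short initial layer. After that we use the calibration of Fischer, Laux and Simon [FLS], replacing the energy by the free energy of the law, as in Yau's entropy method [Y]. The main new steps are Lemmas 7–9. They show that the bulk contributes negligibly to the free energy, to the velocity of the law, and to the stress.

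## 2. The regularised equation

Put $L=1/\varepsilon$ and $\phi(t,x)=\Phi(t/L^2,x/L)$. Then $\phi$ solves (1.1) with $\varepsilon=1$ on the torus $\mathbb T_L$ of side $L$. We rescale $\bar Z$ in the same way and write $\chi^L_t(x)=\chi_{t/L^2}(x/L)$. Norms and integrals now refer to Lebesgue measure on $\mathbb T_L$. Set
$$\lambda=\log L,\quad \tau=\lambda^2,\quad t_0=\tau+1,\quad \eta=\lambda^{-15},\quad\eta_1=\lambda^{-12},\quad \ell=L^{-m}.$$
The constant $m\ge100$ is fixed in Section 3. Constants $C$ do not depend on $L$, which is assumed large. A quantity is *negligible* if it is $O(L^{-n})$ for every $n$.

Let $A=2-\Delta$. Let $V$ be the space of real trigonometric polynomials with frequencies $|k|\le\ell^{-2}$, with the $L^2$ inner product. Write $P$ for the projection onto $V$ and $\mathrm D$ for the gradient on $V$.

Put $K=Pe^{\ell^2\Delta}$. Its kernel differs from the heat kernel by $O(e^{-1/\ell})$ in $C^2$. Hence $K1=1$ and, for $j=1,2$,
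$$\int|K|e^{|x|}\le1+C\ell,\qquad\int|\nabla^jK|e^{|x|}\le C\ell^{-j},\qquad\|Kf-f\|_\infty\le C\ell\|\nabla f\|_\infty.\tag{2.1}$$

Let $c_K=\theta L^{-2}\operatorname{Tr}(K^2A^{-1})\le C\theta\lambda$. Fix an even smooth cutoff $0\le\varkappa\le1$, equal to 1 on $[-\frac32,\frac32]$ and supported in $[-2,2]$. Define
$$W(z)=\tfrac14(1-z^2)^2,\qquad g(z)=\varkappa(z)\big((3+3c_K)z-z^3\big).$$
Let $U$ be the even bounded function with $U'=-g$ and $U(z)=W(z)-z^2-\frac32c_Kz^2$ for $|z|\le\frac32$. Note that
$$|g|\le2+6c_K,\qquad |g'(z)|\le1\ \text{ if }\ \big||z|-1\big|\le0.1.\tag{2.2}$$

Let $q(z)=\tanh(z/\sqrt2)$. Choose a smooth $\bar d$ on $\mathbb T^2$ that has the sign of $\chi_0$, vanishes only on $\Gamma_0$, and equals the signed distance near $\Gamma_0$. Put $\mathsf d(x)=L\bar d(x/L)$ and $q_0=q(\mathsf d)$. The regularised equation is
$$du=\big(-Au+Kg(Ku)\big)dt+\sqrt{2\theta}\,P\,dB,\qquad u_0=Pq_0.\tag{2.3}$$
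It is the Langevin diffusion on $V$ for
$$\mathcal H(u)=\tfrac12\langle u,Au\rangle+\int U(Ku),$$
and it is reversible for the probability measure $\mu\propto e^{-\mathcal H/\theta}du$. Write $u=Z+w$, where $Z=P\bar Z$ and
$$w_t=e^{-tA}Pq_0+\int_0^te^{-(t-s)A}Kg(Ku_s)\,ds.\tag{2.4}$$

**Proposition 2.** *In both cases of Theorem 1, $\sup_{t\le TL^2}L^{-2}\|w_t-\chi^L_t\|_1\to0$ in probability.*

From (2.1), (2.2) and heat kernel bounds, including $\|\nabla^2e^{-sA}K\|_{\infty\to\infty}\le Ce^{-2s}/(s+\ell^2)$, we obtain the deterministic estimates
$$|w|\le1+\eta,\quad|\nabla w|\le C,\quad|\nabla^2w|\le C\lambda,\quad\|w_t-w_s\|_\infty\le C|t-s|^{1/2}.\tag{2.5}$$

The Gaussian field $Z$ has variance at most $C\lambda^{-39}$, and its mean-square Hölder constants are polynomial in $L$. By the inequalities of Dudley and Borell, the events
$$G_t=\Big\{\sup_{(t-2\tau)_+\le s\le t}\|Z_s\|_\infty\le\eta\Big\},\qquad G_*=\Big\{\sup_{s\le L^3}\|Z_s\|_\infty\le\eta\Big\}$$
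fail with negligible probability, uniformly in $t$. Moments of $\|u_t\|_{C^2}$ are polynomial in $L$, uniformly in $t$. We therefore discard the complements of these events when taking expectations of polynomially bounded quantities.

## 3. Proposition 2 implies Theorem 1

**Step 1: stochastic estimates.** Let $H_k$ be the Hermite polynomials with variance $c_K$, and set
$$\mathcal M_t=1+\max_{k\le3}\|\bar Z_t^{:k:}\|_{C^{-1/4}},\qquad\mathcal D_t=\max_{k\le3}\|\bar Z^{:k:}_t-H_k(K\bar Z_t)\|_{C^{-1/4}}.$$
The standard construction of Wick powers [DD, MW] gives a universal $\gamma\in(0,\frac14]$ such that
$$\mathbb E\int_0^{TL^2}\mathcal M_t^8\,dt\le CL^4,\qquad\mathbb E\int_0^{TL^2}\mathcal D_t^2\,dt\le CL^4\ell^\gamma.\tag{3.1}$$

We indicate the dependence on the parameters. By Hausdorff–Young, the covariance functions of the pair $(\bar Z_t,K\bar Z_t)$ are bounded in each $L^r$, $2\le r<\infty$, uniformly in $t$ and $L$. They differ from one another by $O(\ell^{1/r})$ in $L^r$. The stationary variances exceed those at time $t$ by two amounts of size $O(1+\log_+(1/t))$, which differ by $O(\ell^{1/4}t^{-1/8})$. Wick's formula, hypercontractivity and Besov embedding now give (3.1), with the volume contributing at most $L^2$.

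**Step 2: coupling.** First suppose that $\phi_0-q_0$ is a negligible constant. Fix $m$ so that $\ell^{\gamma/2}\le\theta L^{-13}$, and put $M=L^5$.

Write $\phi=\bar Z+Y$. Let $\tilde u=Z+\tilde w$ solve (2.3) with the additional drift $MPe_t\mathbf 1_{t<t_*}$, where
$$e=Y-\tilde w,\qquad t_*=\inf\{t:\|e_t\|_2^2\ge\ell^{\gamma/2}\}.$$
By Girsanov's theorem, the law of $\tilde u$ on $[0,TL^2]$ has relative entropy at most $CM^2\ell^{\gamma/2}L^2/\theta\le C/L$ with respect to that of $u$. Their total variation distance therefore tends to zero.

Since $H^{3/2}\subset C^{1/2}$, the Duhamel integral of the additional drift has $C^{1/2}$ norm at most $CM\ell^{\gamma/4}\le\eta$. By (2.4), Proposition 2 thus holds for $\tilde w$ as well. Moreover $\|\tilde w\|_{C^{1/2}}\le C$, and $|K\tilde u|\le\frac32$ on $G_*$. It remains to prove $\mathbb P(t_*\le TL^2)\to0$.

Put $\hat u=\bar Z+\tilde w$, so that $K\hat u=K\tilde u$. Before $t_*$,
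$$\partial_te=-(A+MP)e+3e-3\,{:}\hat u^2{:}\,e-3\hat ue^2-e^3+R,\qquad R=3\hat u-{:}\hat u^3{:}-Kg(K\hat u).$$
On $G_*$ we have $g(K\hat u)=3K\hat u-H_3(K\hat u)$. Expand both cubes binomially, and use
$$\|(1-K)f\|_{C^{-1/2}}\le C\ell^{1/4}\|f\|_{C^{-1/4}},\qquad\|(1-K)\tilde w\|_{C^{3/8}}\le C\ell^{1/8}.$$
This gives $\|R\|_{H^{-1}}\le CL\|R\|_{C^{-1/2}}\le CL(\ell^{1/8}\mathcal M+\mathcal D)$.

Besov duality and interpolation give $|\langle f,f'\rangle|\le C\|f\|_{C^{-1/4}}\|f'\|_1^{1/2}\|f'\|_{W^{1,1}}^{1/2}$. Hence
$$|\langle{:}\hat u^2{:},e^2\rangle|\le C\mathcal M\|e\|_2^{3/2}\|e\|_{H^1}^{1/2},\qquad|\langle\hat u,e^3\rangle|\le C\mathcal M\|e\|_2^{1/2}\|e\|_4^2\|e\|_{H^1}^{1/2}.$$
Also $\langle(A+MP)e,e\rangle\ge\frac12\|e\|_{H^1}^2+M\|e\|_2^2$, because $\ell^{-4}\ge2M$. Testing with $e$ and applying Young's inequality yields
$$\frac d{dt}\|e\|_2^2\le(C\mathcal M^4-2M)\|e\|_2^2+CL^2(\ell^{1/4}\mathcal M^2+\mathcal D^2).$$
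By (3.1), $\mathbb E\int(C\mathcal M^4-2M)_+dt\le CL^4/M\to0$. The time integral of the last term has expectation $O(L^6\ell^\gamma)=o(\ell^{\gamma/2})$, and $\|e_0\|_2$ is negligible. Gronwall's lemma gives $\mathbb P(t_*\le TL^2)\to0$.

**Step 3: general data.** Equation (1.1) preserves order, since its mollified versions do. Data as in Theorem 1 lie between two data of the type in Step 2, built from the parallel curves $\{\bar d=\pm a\}$.

As $a\to0$, the phase functions of these two flows converge to $\chi$ in $C([0,T];L^1)$. In case (i) this is continuous dependence for smooth flows. In case (ii) the enclosed regions are nested, and their areas decrease at the common rate $2\pi$ until extinction [GH, Gr]. Theorem 1 follows. ∎

The rest of the paper proves Proposition 2.

## 4. Locality in the pure phases

**Lemma 3.** *There is $\kappa>0$ with the following property. Let $\omega>0$, with $\log\omega$ $\kappa$-Lipschitz in time and in space. Suppose that, for $s\ge s_0$,*
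$$\partial_s\delta=-A\delta+Kf,\qquad|f|\le|K\delta|+\omega,\qquad|\delta_{s_0}|\le\omega_{s_0}.$$
*Then $|\delta|+|K\delta|\le C\omega$. Moreover $|\nabla^j\delta_s|\le C\ell^{-j}\omega_s$ for $j\le2$ and $s\ge s_0+1$.*

*Proof.* We have $e^{-rA}\omega_{s-r}\le k(r)\omega_s$, where $k(r)=e^{-2r}\mathbb Ee^{\kappa(r+\sqrt{2r}|\mathsf g|)}$ and $\mathsf g$ is a standard Gaussian vector. For small $\kappa$, $k$ is bounded and $\int_0^\infty k\le0.6$. By Duhamel's formula and (2.1), the supremum $S$ of $|\delta|/\omega$ over a bounded time interval satisfies $S\le C+0.7(S+1)$. The derivative bounds follow from Duhamel's formula on $[s-1,s]$. ∎

For $t\ge\tau$, let $u^\pm=Z'+w^\pm$ solve (2.3) on $[t-\tau,t]$, starting from the constants $\pm1$. Here $Z'$ is the stochastic convolution restarted from zero at time $t-\tau$. The functions $w^\pm$ satisfy (2.5).

On $G_t$ we have $|Z'|\le2\eta$. By (2.2), Lemma 3 applies to $\delta=w^\pm\mp1$ with $\omega=3\eta$ as long as $|\delta|\le0.05$. Continuity in time and Duhamel's formula then give
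$$\|w^\pm_s\mp1\|_{C^1}\le C\eta\qquad\text{on }G_t,\text{ for }t-\tau\le s\le t.\tag{4.1}$$

Define $\mathcal B_s=\{|w_s|\le0.97\}$ and
$$\Lambda_t=\{x:\ |w_s(y)|\le0.95\text{ for some }s\in[t-\tau,t],\ |y-x|\le\tau\}.$$
Let $\Lambda_t^*$ be the $2\tau$-neighbourhood of $\Lambda_t$. If $x\in\Lambda_t^*$, then by (2.5) the set of $(s,y)$ with $s\in[t-\tau,t]$, $y\in\mathcal B_s$ and $|y-x|\le4\tau$ has measure at least $1/C$. Integrating over $x$ gives
$$\mathbb E|\Lambda_t^*|\le C\lambda^6\beta,\qquad\beta:=\sup_{s\ge0}\mathbb E|\mathcal B_s|\le L^2.\tag{4.2}$$
Let $\sigma(x)=\operatorname{sign}w_{t-\tau}(x)$, with $\operatorname{sign}0=1$.

**Lemma 4.** *On $G_t$, for $x\notin\Lambda_t$, the differences $w_t-w_t^{\sigma(x)}$ and $Z_t-Z_t'$ are negligible at $x$, together with their first two derivatives. So is $K(u_t-u_t^{\sigma(x)})(x)$. In particular, $|w_t(x)-\sigma(x)|\le C_1\eta$ for a constant $C_1$.*

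*Proof.* Write $\sigma=\sigma(x)$. On the cylinder $[t-\tau,t]\times\{|y-x|\le\tau\}$, both $Ku$ and $Ku^\sigma$ are within $0.1$ of $\sigma$. By (2.2), Lemma 3 applies to $\delta=u-u^\sigma$ with
$$\omega_s(y)=5e^{-\kappa(s-t+\tau)}+5e^{\kappa(|y-x|-\tau)}.$$
The value $\omega_t(x)$ is negligible. Finally, $Z_t-Z'_t=e^{-\tau A}Z_{t-\tau}$ is negligible in $C^2$. ∎

**A discretised profile.** Partition $\mathbb T_L$ into equal squares with side in $[\eta/2,\eta]$. On each square define $Q_t$ from the value $z$ of $w_t$ at its centre. If $|z|\ge1-C_1\eta$, put $Q_t=\operatorname{sign}z$. Otherwise round $z$ towards zero to a multiple of $\eta$.

Let $h_t$ be the convolution of $Q_t$ with a standard even mollifier of radius $(\eta/\lambda)^{1/2}$. Since $|Q_t-w_t|\le C\eta$, (2.5) gives the deterministic bounds
$$|h_t|\le1,\quad|h_t-w_t|\le C\eta,\quad|\nabla(h_t-w_t)|\le C\sqrt{\lambda\eta}=C\lambda^{-7},\quad\|h_t\|_{C^2}\le C_2\lambda.\tag{4.3}$$

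Call $h$ a *profile* if $|h|\le1$ and $\|h\|_{C^2}\le C_2\lambda$. Let $\Sigma(h)$ be the closure of $\{|h|<1\}$, and let $n(h)$ be the area of its $\tau$-neighbourhood. Let $k(Q)$ be the number of squares on which $|Q|<1$. Lemma 4 shows that, on $G_t$,
$$\Sigma(h_t)\subset\Lambda_t^*,\qquad n(h_t)\le|\Lambda_t^*|,\qquad k(Q_t)\le C\eta^{-2}|\Lambda_t^*|.\tag{4.4}$$

## 5. The free energy

Write $\mathcal E(h)=\int\big(\frac12|\nabla h|^2+W(h)\big)$. Define
$$N(z)=\varkappa(z/\eta_1)\big(1+2z+U(1+z)\big)=\varkappa(z/\eta_1)\big(z^3+\tfrac14z^4-\tfrac32c_K(1+z)^2\big).$$
Since $c_K\le\eta_1^3$, we have $|N|+|N'|\le\eta$ and $|N''|\le\frac12$. For a profile $h$, put
$$\mathcal H_h(\varphi)=\tfrac12\langle\varphi,A\varphi\rangle+\int N(hK\varphi),\qquad\mathcal Z_h=\int_Ve^{-\mathcal H_h/\theta}d\varphi.$$
The Hessian of $\mathcal H_h$ is at least the identity.

**Lemma 5.** *For a profile $h$ and $\varphi\in V$ with $|\varphi|\le\eta_1$,*
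$$\mathcal H(Kh+\varphi)=\mathcal E(h)+\mathcal H_h(\varphi)+O\big(\lambda\eta_1n(h)+1\big).\tag{5.1}$$
*Moreover,*
$$\theta|\log\mathcal Z_h-\log\mathcal Z_1|\le2\eta\,n(h)+1.\tag{5.2}$$

*Proof.* Since $|K^2h-h|\le C\ell\lambda$,
$$\mathcal H(Kh+\varphi)=\tfrac12\langle\varphi,A\varphi\rangle+\int\Big[\tfrac12|\nabla h|^2+h^2+(Ah)K\varphi+U(h+K\varphi)\Big]+O(1).$$
Off $\Sigma(h)$ the bracket equals $N(hK\varphi)$. On $\Sigma(h)$ it equals $\frac12|\nabla h|^2+W(h)+O(\lambda\eta_1)$. This proves (5.1).

Let $\nu_{h,r}$ be the Gibbs measure of $\mathcal H_h$ with $N$ replaced by $rN$. Differentiating in $r$ gives
$$\theta\log\frac{\mathcal Z_1}{\mathcal Z_h}=\int_0^1\!\!\int\Big(\nu_{h,r}\big[N(h(x)K\varphi(x))\big]-\nu_{1,r}\big[N(K\varphi(x))\big]\Big)dx\,dr.$$
The integrand is bounded by $2\eta$.

Suppose $\operatorname{dist}(x,\Sigma(h))>\tau$. Then $h$ equals a constant $\sigma=\pm1$ on $\{|y-x|\le\tau\}$. Run the Langevin dynamics of $\nu_{h,r}$ and $\nu_{\sigma,r}$ from zero with the same noise. Their difference satisfies Lemma 3 with $\omega=e^{\kappa(|y-x|-\tau)}$. Letting time tend to infinity, and using the symmetry $\varphi\mapsto\sigma\varphi$, shows that the integrand at $x$ is negligible. ∎

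Let $\rho_t$ be the density of $u_t$, and let $\mu'=\mathcal Z_1^{-1}e^{-\mathcal H/\theta}du$. Define the free energy, the current velocity and the dissipation by
$$F(t)=\theta\,\mathbb E\log\frac{d\rho_t}{d\mu'}(u_t),\qquad v_t=-(\mathrm D\mathcal H+\theta\,\mathrm D\log\rho_t)(u_t),\qquad I(t)=\mathbb E\|v_t\|_2^2.$$
The drift in (2.3) is linear plus a bounded smooth map with bounded derivatives. The classical Fokker–Planck identities therefore hold for $t>0$:
$$F'=-I,\qquad\frac d{dt}\mathbb E\,\Psi(u_t)=\mathbb E\langle\mathrm D\Psi(u_t),v_t\rangle\quad\text{for polynomials }\Psi.\tag{5.3}$$
We write $H(\cdot|\cdot)$ for relative entropy.

**Lemma 6 (initial layer).** *On $G_*$, $\|w_t-q_0\|_\infty\le C\tau\eta$ for $t\le t_0$. Moreover,*
$$F(\tau)\le\mathcal E(q_0)+CL/\lambda\le CL.$$

*Proof.* Let $\mathcal L=\Delta-W''(q_0)$. Direct differentiation gives
$$\Delta q_0-W'(q_0)=O(1/L),\qquad\mathcal Lq'(\mathsf d)=O(1/L),\qquad\mathcal L1=-2+3\sqrt2\,q'(\mathsf d).$$
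Thus $(\partial_t-\mathcal L)(1+5tq'(\mathsf d))\ge1$ for $t\le t_0$. This is a barrier of Fife–McLeod type [FM].

On $G_*$, the difference $\delta=w-q_0$ is initially negligible and satisfies $|(\partial_t-\mathcal L)\delta|\le C(\eta+\delta^2)$. By the maximum principle, $S(t)=\sup_{s\le t}\|\delta_s\|_\infty$ obeys $S\le C\tau(\eta+S^2)$. Since $\tau^2\eta\to0$, continuity gives $S\le C\tau\eta$.

Choose a profile $h$ with $\Sigma(h)\subset\{|\mathsf d|\le\tau\}$ and with $h-q_0$ negligible in $C^2$. Then $n(h)\le C\tau L$. On $G_*$, the field $\varphi_t=u_t-Kh$ satisfies $|\varphi_t|\le\eta_1$ for $t\le\tau$. Consider
$$b_t:=\mathrm D\mathcal H(u_t)-\mathrm D\mathcal H_h(\varphi_t)=K\big[Ah-g(K^2h+K\varphi_t)-hN'(hK\varphi_t)\big].$$
The bracket is always bounded. On $G_*$ it is $O(\ell)$ off $\Sigma(h)$ and $O(\eta_1)$ on $\Sigma(h)$. Hence $\mathbb E\|b_t\|_2^2\le C\eta_1^2\tau L$ for $t\le\tau$.

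Let $\nu$ be the translate of $\nu_{h,1}$ by $Kh$. The Fokker–Planck equation, Young's inequality and the Bakry–Émery logarithmic Sobolev inequality [BGL] give
$$\frac d{dt}\theta H(\rho_t|\nu)\le-\frac{\theta^2}2\mathbb E\Big\|\mathrm D\log\frac{d\rho_t}{d\nu}\Big\|_2^2+\frac12\mathbb E\|b_t\|_2^2\le-\theta H(\rho_t|\nu)+\frac12\mathbb E\|b_t\|_2^2.$$

Also $H(\rho_1|\nu)\le L^C$. Indeed, by Girsanov's theorem $\rho_1$ has entropy at most $CL^2/\theta$ relative to the Gaussian law of $e^{-A}u_0+Z_1$. The log-density of that Gaussian law with respect to $\nu$ is at most $L^C(1+\|u\|_2^2)$.

It follows that $\theta H(\rho_\tau|\nu)\le C\eta_1^2\tau L$. Now apply Lemma 5 to the identity
$$F(\tau)=\theta H(\rho_\tau|\nu)+\mathbb E\big[\mathcal H(u_\tau)-\mathcal H_h(\varphi_\tau)\big]+\theta\log(\mathcal Z_1/\mathcal Z_h).\qquad∎$$

**Lemma 7 (free energy controls interface energy).** *We have $\beta\le CL$ and $\int_\tau^\infty I\,dt\le CL$. For all $t\ge\tau$,*
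$$\mathbb E\,\mathcal E(h_t)\le F(t)+CL/\lambda,\qquad\theta H(\rho_t|\mu)\le F(t)+CL/\lambda.$$

*Proof.* We use a Peierls-type count of the possible values $Q$ of $Q_t$. Values on adjacent squares differ by $O(\eta)$. So if $k(Q)\ge1$, then $Q$ is determined by the squares where $|Q|<1$ and its values there. There are thus at most $2L^{3k}$ possibilities with $k(Q)=k$. The weights $\pi(Q)=\frac14L^{-4k(Q)}$ have sum at most 1.

Let $h_Q$ be the mollification of $Q$, and let $S_Q=\{u\in V:|u-Kh_Q|\le\eta_1\}$. Lemma 5 gives
$$\theta\log\mu'(S_Q)\le-\mathcal E(h_Q)+C\lambda\eta_1n(h_Q)+C.$$
Define $\Psi$ by
$$e^\Psi=\frac1{\mu'(V)}+\sum_Q\frac{\pi(Q)}{\mu'(S_Q)}\mathbf 1_{S_Q}.$$
Then $\int e^\Psi d\mu'\le2$, so the entropy inequality gives $\theta\,\mathbb E\Psi(u_t)\le F(t)+\theta\log2$. Since $U$ and $N$ are bounded, $\theta\Psi\ge-CL^2$ everywhere.

On $G_t$ we have $u_t\in S_{Q_t}$, and (4.4) yields
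$$\theta\Psi(u_t)\ge\mathcal E(h_t)-C(\lambda\eta_1+\theta\lambda\eta^{-2})|\Lambda_t^*|-C\ge\mathcal E(h_t)-C\lambda^{-9}|\Lambda^*_t|-C.$$
By (4.2),
$$\mathbb E\,\mathcal E(h_t)\le F(t)+C\lambda^{-3}\beta+C.\tag{5.4}$$

Now $|\mathcal B_t|\le C\mathcal E(h_t)$, and $F(t)\le CL$ for $t\ge\tau$. For $t\le\tau$, Lemma 6 gives $\mathbb E|\mathcal B_t|\le CL$. Hence $\beta\le CL+C\lambda^{-3}\beta$, so $\beta\le CL$.

Inserting this in (5.4) proves the energy bound and shows $F\ge-CL/\lambda$. The bound on $\int I$ follows from (5.3). Finally, $\mu$ is a bounded perturbation of a Gaussian measure, so it satisfies a logarithmic Sobolev inequality and $H(\rho_t|\mu)\to0$ as $t\to\infty$. Therefore $\theta H(\rho_t|\mu)=F(t)-F(\infty)\le F(t)+CL/\lambda$. ∎

## 6. Velocity and stress

The next estimate gains a factor $L^{1/2}$ over Cauchy–Schwarz. It expresses that $v$ is concentrated near the interface.

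**Lemma 8.** $\displaystyle\int_{t_0}^{TL^2}\mathbb E\|v_t\|_{W^{1,1}}\,dt\le CL^2$.

*Proof.* Let $J$ be the derivative of the stochastic flow of (2.3) over a unit time interval. It is the solution operator of
$$\partial_sa=-Aa+K\big(g'(Ku_s)Ka\big).\tag{6.1}$$
Put $f_t=d\rho_t/d\mu$. Reversibility gives $f_t(z)=\mathbb E_zf_{t-1}(u_1)$, and so
$$\mathrm Df_t(z)=\mathbb E_z[J^*\mathrm Df_{t-1}(u_1)].$$
The generator in (6.1) is symmetric, so reversing the path turns $J^*$ into $J$. Hence, for every norm on $V$,
$$\mathbb E\|v_t\|=\theta\int\|\mathrm Df_t\|\,d\mu\le\theta\,\mathbb E_\mu\|J\,\mathrm Df_{t-1}(u_0)\|=\mathbb E\|a_t\|,$$
where $a$ solves (6.1) on $[t-1,t]$ with $a_{t-1}=v_{t-1}$.

Since $g'$ is bounded, $\|a_s\|_2\le C\|v_{t-1}\|_2$ and $\|\nabla a_t\|_1\le C\|v_{t-1}\|_1$. Furthermore,
$$\frac d{ds}\|a\|_1\le-(1-C\ell)\|a\|_1+C\big|\{|g'(Ku_s)|>1\}\big|^{1/2}\|a\|_2.$$
On $G_s$ the set appearing here lies in $\mathcal B_s$, so its expected area is at most $CL$. Writing $\mathsf n(t)=\mathbb E\|v_t\|_1$, we obtain
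$$\mathsf n(t)\le\tfrac12\mathsf n(t-1)+C\sqrt{L\,I(t-1)},\qquad\mathbb E\|\nabla v_t\|_1\le C\mathsf n(t-1).$$
Integrate over $[t_0,TL^2]$, using $\mathsf n\le L\sqrt I$ on $[\tau,t_0]$ and $\int_\tau^\infty I\le CL$. ∎

Define the stress tensor
$$\mathsf S(h)=\big(\tfrac12|\nabla h|^2+W(h)\big)\mathrm{Id}-\nabla h\otimes\nabla h.$$

**Lemma 9 (stress identity).** *Let $X$ be a smooth deterministic vector field with $|\nabla^jX|\le CL^{-1-j}$ for $j\le2$. For $t\ge\tau$,*
$$\mathbb E\langle v_t,X\cdot\nabla u_t\rangle=\mathbb E\int\nabla X:\mathsf S(h_t)+O\big((\lambda L)^{-1}\big).$$

*Proof.* The map $u\mapsto P(X\cdot\nabla u)$ has trace zero on $V$, since the frequencies $k$ and $-k$ cancel. Integration by parts on $V$ therefore gives
$$\mathbb E\langle v,X\cdot\nabla u\rangle=\mathbb E\langle-Au+Kg(Ku),X\cdot\nabla u\rangle.$$
For smooth $f$,
$$-\langle Af,X\cdot\nabla f\rangle=\int\nabla X:\big[(\tfrac12|\nabla f|^2+f^2)\mathrm{Id}-\nabla f\otimes\nabla f\big].$$
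Insert $u=w+Z$. The term quadratic in $Z$ has mean zero, by translation invariance and $\int\nabla X=0$. The mixed terms equal
$$\big\langle Z,\ 2\nabla X:\nabla^2w+(\operatorname{div}X)Aw+\Delta X\cdot\nabla w\big\rangle.$$
The last summand contributes $O(\eta/L)$.

For the nonlinearity,
$$\langle Kg(Ku),X\cdot\nabla u\rangle=\int(\operatorname{div}X)U(Ku)+\langle g(Ku),[K,X\cdot\nabla]u\rangle.$$
In the commutator we may replace $K$ by convolution with the Euclidean heat kernel $k_\ell$ at time $\ell^2$, at negligible cost. The commutator applied to $f$ is then
$$\int k_\ell(z)\big(X(x-z)-X(x)\big)\cdot\nabla f(x-z)\,dz.$$
For $f=w$ this is $O(\ell\|\nabla X\|_\infty)$. For $f=Z$, expand $X$ to first order, use $-zk_\ell=2\ell^2\nabla k_\ell$, and integrate the remainder by parts. The result is $2\ell^2\nabla X:\nabla^2KZ+O(\ell\|\nabla^2X\|_\infty\|Z\|_\infty)$.

Altogether,
$$\mathbb E\langle v_t,X\cdot\nabla u_t\rangle=\mathbb E\int\nabla X:\mathcal T(w_t,Z_t)+O(\eta/L),$$
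where
$$\begin{aligned}\mathcal T(w,Z)={}&\big(\tfrac12|\nabla w|^2+w^2+U(K(w+Z))+Z\,Aw\big)\mathrm{Id}-\nabla w\otimes\nabla w\\&+2Z\nabla^2w+2\ell^2g(K(w+Z))\nabla^2KZ.\end{aligned}$$

We now cancel the bulk. Put $\mathcal T^\pm=\mathcal T(w_t^\pm,Z_t')$. Since $\mathcal T$ is even and translation covariant, $\mathbb E\mathcal T^+(x)$ and $\mathbb E\mathcal T^-(x)$ equal the same constant matrix. The sign $\sigma(x)$ is determined at time $t-\tau$, so it is independent of $\mathcal T^\pm$. Therefore
$$\mathbb E\int\nabla X(x):\mathcal T^{\sigma(x)}(x)\,dx=0.$$

On $G_t$, consider the difference $\mathcal T(w_t,Z_t)-\mathcal T^{\sigma}-\mathsf S(h_t)$. It is $O(\lambda^{-7})$ everywhere, by (2.5), (4.1) and (4.3). It is negligible off $\Lambda_t^*$, by Lemma 4 and (4.4). By (4.2) and Lemma 7, its contribution is at most $CL^{-2}\lambda^{-7}\lambda^6L=C/(\lambda L)$. ∎

## 7. The relative energy

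In this section the flow is smooth on $[0,T]$. Let $d$ be the signed distance to $\Gamma_t$ in $\mathbb T^2$, positive where $\chi_t=1$. Then $\partial_td=\Delta d$ on $\Gamma_t$.

Following [FLS], set
$$\bar\xi=\zeta(d)\nabla d,\qquad \bar X=-\zeta_1(d)\,\partial_td\,\nabla d.$$
The cutoffs are smooth and have small support. Near zero, $\zeta(d)=1-d^2$ and $\zeta_1=1$. Away from zero, $0\le\zeta<1$. On $\mathbb T_L$ put
$$\xi_t(x)=\bar\xi(t/L^2,x/L),\qquad X_t(x)=L^{-1}\bar X(t/L^2,x/L).$$
Let $\psi(z)=(z-z^3/3)/\sqrt2$, so that $\psi'^2=2W$. Define
$$\mathcal R_t(h)=\mathcal E(h)-\int\xi_t\cdot\nabla\psi(h)=\mathcal E(h)+\int(\operatorname{div}\xi_t)\psi(h).$$
With $p=\nabla h$ and $s=\psi'(h)$, we have $\mathcal R_t(h)=\int r$, where
$$r=\tfrac12|p-s\xi|^2+\tfrac12s^2(1-|\xi|^2)\ge(1-|\xi|)|\nabla\psi(h)|.\tag{7.1}$$

The following is a static form of the computation in [FLS].

**Lemma 10.** *For every profile $h$,*
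$$\int\Big[\tfrac14\big((\operatorname{div}\xi)\psi'(h)-X\cdot\nabla h\big)^2+\nabla X:\mathsf S(h)-\partial_t\xi\cdot\nabla\psi(h)\Big]\le CL^{-2}\mathcal R_t(h).$$

*Proof.* The integrand is $L^{-2}$ times a quadratic form in $(s,p)$ with bounded coefficients. Away from $\Gamma_t$ we have $s^2+|p|^2\le Cr$, which suffices.

Near $\Gamma_t$, take derivatives of $d$ and $\bar\xi$ in the original variables. Put $\mathbf n=\nabla d$, $b=\partial_td$ and $p_n=p\cdot\mathbf n$. Then
$$\partial_t\mathbf n=\nabla b,\qquad\mathbf n\cdot\nabla b=0,\qquad(\nabla^2d)\mathbf n=0,\qquad\operatorname{div}\bar\xi=\zeta\Delta d+\zeta'=b+O(|d|).$$
Expanding shows that the quadratic form equals
$$\tfrac14(s\operatorname{div}\bar\xi-bp_n)^2-b(\Delta d)\,r+(p_n-\zeta s)\,p\cdot\nabla b+b\,\nabla^2d(p,p).$$
Each term is $O(|p-s\bar\xi|^2+d^2s^2)=O(r)$. ∎

**Lemma 11.** *For $t_0\le t\le TL^2$,*
$$\mathsf R(t):=F(t)+\mathbb E\int(\operatorname{div}\xi_t)\psi(u_t)\le CL/\lambda,\qquad\mathbb E\,\mathcal R_t(h_t)\le CL/\lambda.$$

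*Proof.* On $G_t$ we have $|u_t-h_t|\le C\eta$. Lemma 7 therefore gives
$$\mathbb E\,\mathcal R_t(h_t)\le\mathsf R(t)+CL/\lambda.\tag{7.2}$$
For $h=q_0$ at time zero, $r=q'(\mathsf d)^2\mathsf d^2/L^2$ near the interface, and $r$ is negligible elsewhere. Thus $\mathcal R_0(q_0)=O(1/L)$. Lemma 6 and the monotonicity of $F$ give $\mathsf R(t_0)\le CL/\lambda$.

By (5.3) and Lemma 9,
$$\begin{aligned}\mathsf R'(t)=\mathbb E\Big[&-\|v\|_2^2+\big\langle v,(\operatorname{div}\xi)\psi'(u)-X\cdot\nabla u\big\rangle\\&+\int\nabla X:\mathsf S(h_t)+\int(\operatorname{div}\partial_t\xi)\psi(u)\Big]+O\big((\lambda L)^{-1}\big).\end{aligned}$$
Replace $u$ by $h_t$. In the last integral this costs $O(\eta/L)$. In the scalar product, integrate by parts in space. The cost is at most $C\eta L^{-1}\mathbb E\|v_t\|_{W^{1,1}}$, plus a negligible multiple of $I(t)^{1/2}$ from the complement of $G_t$. By Lemmas 7 and 8, all the errors integrate in time to $O(L/\lambda)$.

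Now use $-\|v\|_2^2+\langle v,f\rangle\le\frac14\|f\|_2^2$ and Lemma 10 to get
$$\mathsf R(t)\le CL/\lambda+CL^{-2}\int_{t_0}^t\mathbb E\,\mathcal R_s(h_s)\,ds.$$
Together with (7.2), Gronwall's lemma completes the proof. ∎

## 8. Proof of Proposition 2

We first control oscillations in time, using the forward–backward martingale decomposition of Lyons and Zheng [LZ].

**Lemma 12.** *Fix $\alpha>0$ and $b\in(0,1)$. Let $t_0\le t_1\le TL^2$, and let $f_s$ be deterministic functions with $|f_s|\le1$. Then*
$$\mathbb E\max_{s\le t}\Big[L^{-2}\Big|\int f_s(h_t-h_s)\Big|-C_b\alpha L^{-3}\int_s^t\mathcal E(h_r)\,dr\Big]\le2b+\frac{F(t_1)}{\alpha L}+o(1),$$
*where $s,t$ range over the grid of mesh $1/L$ in $[t_1,TL^2]$ starting at $t_1$.*

*Proof.* Choose a smooth function $j$ with $|j(z)-z|\le b$ on $[-1,1]$ and $j'(z)=0$ for $|z|\ge1-b/2$. Put $\Psi_s(u)=\int f_sj(u)$.

Let $\mathscr L$ be the generator of (2.3). Under the stationary law $\mathbb P_\mu$, the quantities
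$$\pm\big(\Psi_s(u_t)-\Psi_s(u_s)\big)-\int_s^t\mathscr L\Psi_s(u_r)\,dr$$
are forward and backward martingale increments. Both have quadratic variation $2\theta\int_s^t\|\mathrm D\Psi_s(u_r)\|_2^2dr$. Applying Cauchy–Schwarz to their exponential martingales gives $\mathbb E_\mu e^{\Xi_{s,t}/\theta}\le2$, where
$$\Xi_{s,t}=\frac\alpha L|\Psi_s(u_t)-\Psi_s(u_s)|-\frac{\alpha^2}{L^2}\int_s^t\|\mathrm D\Psi_s(u_r)\|_2^2\,dr.$$

The law of our process after time $t_1$ has entropy $H(\rho_{t_1}|\mu)$ relative to $\mathbb P_\mu$. There are polynomially many pairs $(s,t)$. The entropy inequality and Lemma 7 therefore give $\mathbb E\max\Xi_{s,t}\le F(t_1)+o(L)$.

On $G_*$ we have $\|\mathrm D\Psi_s(u_r)\|_2^2\le C_b\mathcal E(h_r)$ and $|j(u_r)-h_r|\le b+o(1)$. Dividing by $\alpha L$ proves the claim. ∎

By (2.5) and (4.3), $h_t$ changes by at most $C\eta$ between grid points, so it suffices to consider grid times. Put
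$$\operatorname{err}(t)=L^{-2}\|h_t-\chi^L_t\|_1=L^{-2}\int(1-\chi_t^Lh_t).$$
By Lemma 6, $\sup_{t\le t_0}\operatorname{err}(t)\to0$ in probability.

**Case (i).** Apply Lemma 12 with $t_1=t_0$, $f_s=\chi_s^L$ and $\alpha=a^{-1/2}$, where $a\in(0,1)$. Use Lemma 11 and the bounds
$$\mathcal E(h_r)\le\mathcal R_r(h_r)+CL,\qquad\|\chi^L_t-\chi^L_s\|_1\le C|t-s|.$$
We obtain
$$\limsup_{L\to\infty}\mathbb E\sup_{|t-s|\le aL^2}|\operatorname{err}(t)-\operatorname{err}(s)|\le2b+C_b\sqrt a.\tag{8.1}$$

Next fix $t'\in(0,T]$, and consider any sequence of profiles with $\mathcal R_{t'L^2}(h)=o(L)$. Then $\mathcal E(h)\le CL$. After rescaling to $\mathbb T^2$, the functions $\psi(h)$ are therefore bounded in $BV$, and $W(h)\to0$ in $L^1$. So the rescaled profiles are precompact in $L^1$, and every limit takes values in $\{\pm1\}$. By (7.1), every limit is constant on each component of $\mathbb T^2\setminus\Gamma_{t'}$.

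Let $a_0>0$ be a lower bound for the areas of these components on $[0,T]$. Each limit either equals $\chi_{t'}$ or has $L^1$ distance at least $2a_0$ from it. Lemma 11 thus implies, for every $\delta>0$,
$$\mathbb P\big(\delta\le\operatorname{err}(t'L^2)\le a_0\big)\to0.\tag{8.2}$$

Take $\delta<a_0/2$. In (8.1), choose first $b$ and then $a$ small. With probability arbitrarily close to 1, $\operatorname{err}$ then oscillates by less than $\delta$ on every interval of length $aL^2$. Apply (8.2) at the finitely many times $t'=a,2a,\dots$. Since $\operatorname{err}$ starts near zero, induction shows that it is below $\delta$ at all these times, and hence below $2\delta$ throughout. By (4.3), this proves case (i).

**Case (ii).** By [GH, Gr], the curve stays smooth until an extinction time $T_*$, at which its length and enclosed area tend to zero. It suffices to treat $T\ge T_*$.

Put $t_1=(T_*-a)L^2$. Lemma 11 and case (i), both applied on $[0,T_*-a]$, give
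$$F(t_1)\le-\mathbb E\int(\operatorname{div}\xi_{t_1})\psi(u_{t_1})+o(L)=2\psi(1)\,|\Gamma_{T_*-a}|\,L+o(L).$$
By Lemma 7 and the monotonicity of $F$, the same bound holds for $\mathbb E\,\mathcal E(h_t)$ at every $t\ge t_1$.

Apply Lemma 12 with $\alpha=1$, $s=t_1$, and $f$ equal to the constant exterior phase $\chi_{T_*}$. This gives
$$\limsup_{L\to\infty}\mathbb E\sup_{t_1\le t\le TL^2}\operatorname{err}(t)\le2\|\chi_{T_*-a}-\chi_{T_*}\|_{L^1(\mathbb T^2)}+2b+C_b|\Gamma_{T_*-a}|,$$
where $C_b$ does not depend on $a$. Let $a\to0$ and then $b\to0$. This proves Proposition 2, and with it Theorem 1. ∎
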